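\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Ff}{\mathbf{F}}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Tt}{\mathbb{T}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\what}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\sumstar}{\sideset{}{^\star}\sum}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\begin{document}
\title{Algebraic twists of $\mathrm{GL}_3$ forms above the arithmetic progression range}
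\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the correlation of the coefficients of a cusp form for $\mathrm{SL}_3(\Zz)$ with a function of period $q$. We save a power for all lengths $X\geq q^{1+\eta}$, for every modulus and every periodic function; in this generality the range is sharp. For trace functions of suitably factorable modulus we also raise the saving at $X=q^{3/2}$ from $q^{3/40}$ to $q^{1/10}$. Both results improve a theorem of Lin and Michel.
\end{abstract}

\maketitle

\section{Introduction}

Fix a Hecke--Maass cusp form $\varphi$ for $\mathrm{SL}_3(\Zz)$, with Fourier coefficients $\lambda_\varphi(n,r)$. Given $K:\Zz/q\Zz\to\Cc$, an integer $r\geq1$ and a smooth weight $V$, we look for a power saving in
$$\mc C_V(X;\varphi,K)=\sum_{n\geq1}\lambda_\varphi(n,r)K(n)V\Bigl(\frac nX\Bigr).$$
The problem gets harder as $X$ decreases, and there are two landmarks.
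\begin{itemize}
\item[--] The \emph{convexity range} $X=q^{3/2}$. For a Dirichlet character $K=\chi$, this is the length which decides subconvexity for $L(\varphi\times\chi,1/2)$.
\item[--] The \emph{arithmetic progression} (a.p.) \emph{range} $X=q$. For $K=\mathrm{Kl}_3$, a saving around this length would take the level of distribution of $\lambda_\varphi(n,1)$ beyond $1/2$.
\end{itemize}

After the work of Munshi \cite{Mu2,Mu4} and Holowinsky--Nelson \cite{HN} on characters, Kowalski, Lin, Michel and Sawin \cite{KLMS} obtained a saving from $X=q^{4/3+\eta}$ on, for $q$ prime and $K$ with bounded Fourier transform. Lin and Michel \cite{LM} then considered $q=q_0q_1$ with $q_0$ a prime not dividing $q_1$, and $K=K_0K_1$ with $K_i$ defined modulo $q_i$. When $K_0$ is the trace function of a ``good'' sheaf (one with no slope $1$ at $\infty$) they proved, for $r=1$, $V$ fixed and $X\geq q^2q_0^{-2}$, that
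\begin{equation}\label{LMbound}
\mc C_V(X;\varphi,K)\ll X^{o(1)}\|\what K_1\|_\infty\bigl(X^{1/4}q^{1/2}q_0^{1/2}+X^{3/4}q_0^{3/4}+X^{3/4}q^{1/2}q_0^{-1/2}\bigr).
\end{equation}
In the best case $q_0\asymp q^{2/5}$, this is non-trivial for $X\geq q^{6/5+\eta}$ and saves $q^{3/40}$ in the convexity range. They set the goal of coming as near as possible to the a.p. range.

Here we cover every length above the a.p. range, with no assumption on $q$ or $K$. In the setting of \cite{LM} we also increase the saving in the convexity range. Our conventions are the following.
\begin{itemize}
\item For a function $K$ modulo $q$ we put
$$\|K\|_2^2=\frac1q\sum_{x\bmod q}|K(x)|^2,\qquad \what K(n)=\frac1{q^{1/2}}\sum_{x\bmod q}K(x)e\Bigl(\frac{nx}q\Bigr).$$
Thus $\|K\|_2\leq\min(\|K\|_\infty,\|\what K\|_\infty)$.
\item The function $V$ is smooth, supported in $[1,2]$, and $V^{(j)}\ll_jZ^j$ for all $j\geq 0$, where $Z\geq1$.
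\item A \emph{Fourier sheaf} is a geometrically irreducible middle extension sheaf on the affine line over a prime field, pure of weight $0$, which is geometrically neither constant nor an Artin--Schreier sheaf. Its complexity is the conductor of \cite{FKM}. Good sheaves are Fourier.
\end{itemize}

\begin{theorem}\label{thmA}
Let $0<\eta<1$. For every $q\geq1$, every $K:\Zz/q\Zz\to\Cc$, every $r\geq1$ and every $X$ with $qZ\leq X^{1-\eta}$, we have
$$\mc C_V(X;\varphi,K)\ll_{\varphi,\eta}r^{1/2}\|K\|_2\,X^{1-\eta^3/4000}.$$
\end{theorem}

\begin{theorem}\label{thmB}
Let $q=q_0q_1$ with $q_0\geq q^{9/25}$ a prime not dividing $q_1$. Let $K=K_0K_1$, where $K_0$ is the trace function modulo $q_0$ of a Fourier sheaf of bounded complexity and $K_1$ is any function modulo $q_1$. For $r=1$ and $q^{13/10}\leq X\leq q^{3/2+o(1)}$ we have
$$\mc C_V(X;\varphi,K)\ll X^{o(1)}Z^3\|\what K_1\|_\infty\bigl(X^{3/4}q_0^{3/4}+X^{9/16}q^{5/8}q_0^{-3/16}\bigr).$$
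\end{theorem}

\begin{remark}
(a) The range of Theorem \ref{thmA} is best possible. If $q\geq X$, let $K(n)=\ov{\lambda_\varphi(n,1)}$ for $X<n\leq2X$, and $K=0$ on the other classes. For $r=1$ and a fixed non-zero $V\geq0$, Rankin--Selberg theory gives $\|K\|_2\ll1$ and $\mc C_V(X;\varphi,K)\asymp X$. The exponent in Theorem \ref{thmA} is small, and near $X=q^{3/2}$ it does not compete with \eqref{LMbound}.

(b) The last term in Theorem \ref{thmB} is smaller than the last term of \eqref{LMbound} when $X^3>q^2q_0^5$. For $q_0=q^{11/30+o(1)}$, $Z=1$ and $\|\what K_1\|_\infty\ll1$ we get
$$\mc C_V(q^{3/2};\varphi,K)\ll q^{3/2-1/10+o(1)}.$$

(c) We do not pass the a.p. range. For trace functions the problem of reaching $X=q^{1-\eta}$, raised in \cite{LM}, stays open. By (a), a solution must use the structure of $K$.
\end{remark}

Theorem \ref{thmA} gives cancellation in almost all progressions to any single modulus $q\leq X^{1-\eta}$.

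\begin{corollary}\label{corAP}
For $V$ fixed and $q\leq X^{1-\eta}$,
$$\frac1q\sum_{a\bmod q}\Bigl|\sum_{n\equiv a\bmod q}\lambda_\varphi(n,1)V\Bigl(\frac nX\Bigr)\Bigr|^2\ll\Bigl(\frac Xq\Bigr)^2X^{-\eta^3/2000}.$$
\end{corollary}

From Theorem \ref{thmB} we deduce a subconvex bound.

\begin{corollary}\label{corL}
Let $\chi$ be a primitive character modulo $q=q_0q_1$, where $q_0=q^{11/30+o(1)}$ is a prime not dividing $q_1$. Then $L(\varphi\times\chi,1/2)\ll_\varphi q^{3/4-1/10+o(1)}$.
\end{corollary}

The exponent in \cite{LM} is $3/4-3/40$. The smaller exponent $5/8$ is known for self-dual $\varphi$ and quadratic characters of prime modulus \cite{Blo}, and in the $t$-aspect \cite{ALM}.

\subsection*{Principle of the proofs}
We approximate the frequencies of $K$ by fractions $a/c$ and apply Voronoi summation. As in \cite{ALM,DLY}, this leads to a large sieve problem for the Kloosterman sums $S(\bar a,n;c)$, where $a$ runs over a sparse set.

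For Theorem \ref{thmA} we take $c=d\ell$ with $d$ a small power of $X$, and we fix $\ell$. Factorable moduli were used in a related way by Munshi \cite{Mu1}. The off-diagonal terms then involve the matrix $(S(\bar a,\kappa\ov{a'};\ell))_{a,a'}$. A high moment shows that its restriction to the sparse set has very few large singular values. Moments of this kind were used for $(S(m,n;\ell))_{m,n}$ by Shkredov \cite{Shk} and Pascadi \cite{Pas}, through the group $\mathrm{SL}_2$. The inversions destroy the group structure, and we rely instead on a cohomological estimate (Proposition \ref{toric}). On the other hand, the symmetry $(a,n)\mapsto(ta,tn)$ turns one large singular value into many. Playing a trace against a multiplicity is the strategy of Sarnak--Xue \cite{SX}, and dilations in the large sieve go back to Forti and Viola (see \cite[\S2.1]{You}). Since $K$ is arbitrary, very few frequencies may be left without a factorable denominator. We control these with Young's large sieve for rationals \cite{You}.

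For Theorem \ref{thmB} we lower the conductor by $q_0$, as in \cite{Mu2,LM}. There the non-zero frequencies are bounded one at a time. We find cancellation in the sum over the two moduli, by means of reciprocity; this is in the spirit of \cite{ALM,DLY,PP}.

\begin{notation}
We write $A\lesssim B$ if $A\ll_\eps X^\eps B$ for all $\eps>0$. All parameters are bounded by a fixed power of $X$, and $X$ is large. We put $e_c(x)=e(x/c)$, and $\|x\|$ is the distance from $x\in\Rr$ to $\Zz$. A star restricts a sum to invertible classes or to primitive characters. We fix an even Schwartz function $w\geq0$ with $w\geq1$ on $[-1,1]$ and $\what w$ supported in $[-1,1]$. Auxiliary parameters are local to each section.
\end{notation}

\section{Proof of Corollaries \ref{corAP} and \ref{corL}}

Let $\ov{K(a)}$ be the inner sum in Corollary \ref{corAP}. Then $\mc C_V(X;\varphi,K)=q\|K\|_2^2$, so Theorem \ref{thmA} gives $\|K\|_2\ll q^{-1}X^{1-\eta^3/4000}$. This is the claim.

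For Corollary \ref{corL}, the approximate functional equation reduces us to bounding $X^{-1/2}\mc C_V(X;\varphi,\chi)$ for $Z=1$ and $X\leq q^{3/2+o(1)}$. If $X\leq q^{13/10}$ the trivial bound is $O(q^{13/20})$. Otherwise we write $\chi=\chi_0\chi_1$ and apply Theorem \ref{thmB}, with a Kummer sheaf and $\|\what\chi_1\|_\infty\leq1$. Both terms of the resulting bound increase with $X$, and both equal $q^{13/20+o(1)}$ at $X=q^{3/2}$.

\section{Proof of Theorem \ref{thmA}}

\subsection{First transformations}
Write $\lambda(n)=\lambda_\varphi(n,1)$. We use the Rankin--Selberg bound $\sum_{n\leq x}|\lambda(n)|^2\ll x$, the bound $\lambda(n)\ll n^{5/14+\eps}$ of \cite{KS}, and the Hecke relation
\begin{equation}\label{hecke}
\lambda_\varphi(n,r)=\sum_{v\mid(n,r)}\mu(v)\lambda(n/v)\ov{\lambda(r/v)}.
\end{equation}
Together they give
\begin{equation}\label{RS}
\sum_{n\leq N}\frac{|\lambda_\varphi(n_1,n)|^2}{n}\lesssim n_1^{5/7}.
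\end{equation}
We also need Miller's theorem \cite{Mil}: uniformly in $\theta\in\Rr$,
\begin{equation}\label{miller}
\sum_{n\leq x}\lambda(n)e(n\theta)\ll_\eps x^{3/4+\eps}.
\end{equation}

Fix a smooth $U$ supported in $[1/2,3]$ and equal to $1$ on $[1,2]$, and set
$$F(\theta)=\sum_n\lambda(n)e(n\theta)U(n/X).$$

\begin{proposition}\label{mass}
Let $q\leq X^{1-\eta}$ and $\mc B=\{\theta\in\Rr/\Zz:\|q\theta\|\leq X^{-\eta}\}$. Then
$$\int_{\mc B}|F(\theta)|^2\,d\theta\ll X^{1-\eta^3/1600}.$$
\end{proposition}

For $q=1$ this concerns shifted convolution sums averaged over $X^\eta$ shifts. Such sums were treated for $\eta>1/4$ in \cite{DLY} and for $\eta>1/6$ in \cite{PP}.

\begin{proof}[Deduction of Theorem \ref{thmA}]
Let $r=1$ and $G(\theta)=\sum_nK(n)V(n/X)e(-n\theta)$. Then $\mc C_V=\int_0^1FG$ and $\int_0^1|G|^2\ll X\|K\|_2^2$. By Poisson summation modulo $q$, we have $G(\theta)\ll X^{-10}\|K\|_2$ unless $\|q\theta\|\leq X^{-0.99\eta}$. Cauchy--Schwarz and Proposition \ref{mass} give $\mc C_V\ll\|K\|_2X^{1-(0.99\eta)^3/3200}$.

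For general $r$, by \eqref{hecke} and $\sum_{v\mid r}|\lambda(r/v)|\ll r^{1/2}$, it suffices to bound $\sum_n\lambda(n)K(vn)V(vn/X)$ for each $v$. If $v>X^{\eta/100}$, Cauchy--Schwarz gives $O(\|K\|_2Xv^{-1/2})$. Otherwise $qZ\leq(X/v)^{1-0.99\eta}$ and $\|K(v\,\cdot)\|_2\leq v^{1/2}\|K\|_2$, and we apply the case $r=1$ with $X/v$ and $0.99\eta$.
\end{proof}

We use the Voronoi formula in the following shape, where $\widetilde W$ is the Mellin transform.

\begin{lemma}\label{voronoi}
Let $W$ be supported in $[1/2,3]$ with $W^{(j)}\ll_jZ^j$. Let $(a,c)=1$ and $N\geq X^{\eps}(cZ)^3/X$. Up to $O(X^{-100})$, the sum $\sum_n\lambda(n)e_c(an)W(n/X)$ equals
$$X^{1/2}\sum_\pm\sum_{n_1\mid c}\int_{|t|\leq X^\eps Z}\gamma_\pm(t)\widetilde W(\tfrac12-it)\Bigl(\frac{c^3}{Xn_1^2}\Bigr)^{it}\mc D^\pm_{n_1}(t;a,c)\,dt,$$
where the $\gamma_\pm$ are bounded functions depending only on $\varphi$, and
$$\mc D^\pm_{n_1}(t;a,c)=\frac1{c^{1/2}}\sum_{n\leq N/n_1^2}\frac{\lambda_\varphi(n_1,n)}{n^{1/2+it}}S\Bigl(\bar a,\pm n;\frac c{n_1}\Bigr).$$
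\end{lemma}

\begin{proof}
By \cite{MS} the sum equals
$$c\sum_\pm\sum_{n_1\mid c}\sum_{n\geq1}\frac{\lambda_\varphi(n_1,n)}{n_1n}S\Bigl(\bar a,\pm n;\frac c{n_1}\Bigr)\frac1{2\pi i}\int_{(\sigma)}\Bigl(\frac{Xn_1^2n}{c^3}\Bigr)^{-s}\mc G_\pm(s)\widetilde W(-s)\,ds.$$
Here $\mc G_\pm(s)$ is holomorphic and $O_\sigma((1+|s|)^{3\sigma+3/2})$ for $\sigma=\mathrm{Re}\,s\geq-1/2$. Moreover $\widetilde W(-s)\ll_{\sigma,A}(1+|s|/Z)^{-A}$. Taking $\sigma$ large removes the terms $n_1^2n>N$. In the other terms we take $\sigma=-1/2$.
\end{proof}

For $Z\geq1$ put $I_Z(a/c)=\int_{|\beta|\leq Z/X}|F(a/c+\beta)|^2d\beta$. We apply the lemma to $W(x)=U(x)e(\beta Xx)$. Plancherel's formula, first in $\beta$ and then in $\log x$, gives
\begin{equation}\label{IZ}
I_Z(a/c)\lesssim\sum_\pm\sum_{n_1\mid c}\int_{|t|\leq X^\eps Z}|\mc D^\pm_{n_1}(t;a,c)|^2dt+X^{-50}.
\end{equation}

\begin{lemma}\label{trivial}
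For any integer $\ell\geq1$ and any $D,Z\geq1$,
$$\sum_{d\leq D}\ \sumstar_{a\bmod d\ell}I_Z\Bigl(\frac a{d\ell}\Bigr)\lesssim Z\Bigl(D^2\ell+\frac{(D\ell Z)^3}X\Bigr).$$
The terms $n_1>n_0$ of \eqref{IZ} contribute at most $n_0^{-2/7}$ times this bound.
\end{lemma}

\begin{proof}
Take $N=X^\eps(D\ell Z)^3/X$. Fix $n_1$ and write $g=(n_1,\ell)$, $n_1=gv$. Then $n_1\mid d\ell$ means $v\mid d$. Parseval's formula gives
$$\sumstar_{a\bmod d\ell}|\mc D^\pm_{n_1}(t;a,d\ell)|^2\leq\sumstar_{x\bmod d\ell/n_1}\Bigl|\sum_{n\leq N/n_1^2}\frac{\lambda_\varphi(n_1,n)}{n^{1/2+it}}e_{d\ell/n_1}(nx)\Bigr|^2.$$
As $d$ varies, the fractions $x/(d\ell/n_1)$ are $gv^2/(D^2\ell)$-spaced. By the classical large sieve and \eqref{RS}, the sum over $d$ is $\lesssim(D^2\ell+N)n_1^{-2/7}v^{-1}$. Now sum over $g\mid\ell$ and $v\leq D$.
\end{proof}

\subsection{Approximation with factorable denominators}
Let $k=\lceil2/\eta\rceil\geq2$, and define parameters by
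$$R^{2k+1}=X,\quad P^{24k^2}=R,\quad G=P^{8k+7},\quad B^2=\frac RG,\quad Q^2=\frac{XP}R,\quad D=R^2,\quad L=\frac{BQ}R.$$
Then
\begin{equation}\label{params}
R^4\leq X^\eta,\quad P^2G^k\leq R^{1/2},\quad L\leq R^k,\quad (DL)^2=RB^2XP,\quad\frac{(DL)^3}X=\frac{D^2LP}{G}.
\end{equation}
Also $P\geq X^{\eta^3/1512}$, so it is enough to show that $\int_{\mc B}|F|^2\lesssim X/P$.

Let $\mc P_1$ and $\mc P_2$ be the sets of primes not dividing $q$ in $(R,2R]$ and $(2R,4R]$ respectively. Each has $\asymp R/\log R$ elements. Let $\mc P\subset[D,8D]$ be the set of products $p_1p_2$ with $p_i\in\mc P_i$.

\begin{proposition}\label{cover}
There is a set $E\subset\Rr/\Zz$ with $\int_E|F|^2\lesssim X/P$ and the following property. For each $\theta\notin E$ there are $\gtrsim RB^2$ integers $d\in\mc P$ such that $|\theta-a/(d\ell)|\leq2/X$ for some $\ell\leq L$ and some $a$ coprime to $d\ell$.
\end{proposition}

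\begin{proof}
Cut $\Rr/\Zz$ into the Farey intervals $[a_1/c_1,a_2/c_2)$ of order $Q$. Such an interval is determined by the coprime pair $(c_1,c_2)$. It has length $1/(c_1c_2)$, and $c_1+c_2>Q$. It contains the reduced fractions
\begin{equation}\label{mediants}
\frac{xa_1+ya_2}{xc_1+yc_2},\qquad1\leq x,y\leq B,\quad(x,y)=1.
\end{equation}
For $p\in\mc P_2$ let $\Omega_p\subset\Ff_p^\times$ be the set of classes $-y\bar x$ with $x,y$ as in \eqref{mediants}. These classes are distinct since $B^2<p$. Put $\mu_p=|\Omega_p|/(p-1)$ and $\Sigma=\sum_{p\in\mc P_2}\mu_p\asymp B^2/\log R$.

Call an interval \emph{long} if $\min(c_1,c_2)<Q/P$. The other intervals have length at most $2P/Q^2=2R/X$. Call one of these \emph{rich} if at least $\Sigma/2$ primes of $\mc P_2$ divide some denominator in \eqref{mediants}, and \emph{poor} otherwise. Let $E_1$ (resp.\ $E_2$) be the set of $\theta$ such that $p_1\theta$ lies in a long (resp.\ poor) interval for at least a third of the $p_1\in\mc P_1$. Let $E_0$ be the set of $\theta$ within $2/X$ of a fraction with denominator at most $2BQ$. We take $E=E_0\cup E_1\cup E_2$.

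If $\theta\notin E$, then $p_1\theta$ lies in a rich interval for at least a third of the $p_1$. Each such $p_1$ gives at least $\Sigma/2$ primes $p_2\in\mc P_2$ with $|p_1\theta-a/(p_2\ell)|\leq2R/X$, $(a,p_2\ell)=1$ and $p_2\ell\leq2BQ$. We have $p_1\nmid a$ because $\theta\notin E_0$. This is the required property. It remains to bound the three integrals.

\emph{The set $E_0$.} Lemma \ref{trivial} gives $\int_{E_0}|F|^2\lesssim(BQ)^2+(BQ)^4/X$, and $(BQ)^2=XP/G\leq X/P$.

\emph{The set $E_1$.} If $p_1\theta$ lies in a long interval, there are $\ell<Q/P$ and $a$ coprime to $\ell$ with $|\theta-a/(p_1\ell)|\leq Z_\ell/X$, where $Z_\ell=2Q/(P\ell)$. The reduced denominator of this fraction is $p_1\ell$ or $\ell$. Averaging over $p_1$ and using Lemma \ref{trivial}, we get
$$\int_{E_1}|F|^2\lesssim\sum_{\ell<Q/P}\frac{Z_\ell}R\Bigl(R^2\ell+\frac{(RQ/P)^3}X\Bigr)\lesssim\frac{RQ^2}{P^2}+\frac{R^2Q^4}{P^4X}\ll\frac XP.$$

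\emph{The set $E_2$.} We first count the poor intervals. In dual form, Young's inequality \cite[Cor.~1.4]{You} states that for any complex numbers $\gamma_\chi$,
\begin{equation}\label{young}
\sum_{\substack{c_1,c_2\leq Q\\(c_1,c_2)=1}}\Bigl|\sum_{s\leq S}\ \sumstar_{\chi\bmod s}\gamma_\chi\chi(c_1)\ov\chi(c_2)\Bigr|^2\ll_\eps(S^2+Q^2)^{1+\eps}\sum_\chi|\gamma_\chi|^2.
\end{equation}
Let $g_p=\mu_p-\mathbf 1_{\Omega_p}(c_1\bar c_2)$ if $p\nmid c_1c_2$, and $g_p=0$ otherwise. This is a combination of the functions $\chi(c_1)\ov\chi(c_2)$ with $\chi$ non-trivial modulo $p$, and the squared moduli of the coefficients sum to at most $\mu_p$. Let $\sigma_k$ be the $k$-th elementary symmetric function of the $g_p$, $p\in\mc P_2$. It has the shape of the inner sum in \eqref{young}, with $S=(4R)^k\ll Q$ and $\sum|\gamma_\chi|^2\leq\Sigma^k$.

For a poor interval we have $\sum g_p\geq\Sigma/2-O(1)$ and $\sum g_p^2\leq\sum|g_p|\leq2\Sigma$. Hence
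$$k!\,\sigma_k=\Bigl(\sum g_p\Bigr)^k+O(\Sigma^{k-1})\gg\Sigma^k.$$
By \eqref{young} there are $\lesssim Q^2\Sigma^{-k}$ poor intervals. Their union $E'$ therefore has measure
$$|E'|\lesssim PG^kR^{-k}\leq R^{1/2-k}/P.$$

Let $c(n)$ be the Fourier coefficients of $\mathbf 1_{E'}$, so that $c(n)\ll Q^2/|n|$. The function $\omega(\theta)=|\mc P_1|^{-1}\sum_{p_1}\mathbf 1_{E'}(p_1\theta)$ has $n$-th coefficient $|\mc P_1|^{-1}\sum_{p_1\mid n}c(n/p_1)$. By Parseval and Cauchy--Schwarz,
$$|E_2|\leq9\int\omega^2\ll|E'|^2+\frac1{|\mc P_1|}\sum_{n\neq0}|c(n)|^2\log(2|n|)\lesssim\frac{R^{-1/2-k}}P=\frac{X^{-1/2}}P.$$
Now \eqref{miller} gives $\int_{E_2}|F|^2\lesssim X/P$.
\end{proof}

\subsection{A large sieve inequality for Kloosterman sums}
Let $\ell^\flat$ be the product of the prime powers $p^v\,\|\,\ell$ for which $v\geq2$ or $p\mid q$. In this subsection $D$ is arbitrary.

\begin{proposition}\label{LS}
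Fix an integer $j\geq1$. Let $\ell\geq1$ and $Y\geq2$ be integers with $Y^j\geq\ell^2$. Let $D,N,T\geq1$ and $H\geq16DTY$. For any complex numbers $b_n$,
$$\sum_{\substack{D\leq d\leq8D\\(d,q\ell)=1}}\frac1{d\ell}\sumstar_{\substack{a\bmod d\ell\\\|qa/(d\ell)\|\leq1/H}}\Bigl|\sum_{n\leq N}b_nS(\bar a,n;d\ell)\Bigr|^2\lesssim\Bigl(TN+D^2\ell\Bigl(\frac{\ell^\flat}T\Bigr)^{1/(2j)}\Bigr)\sum_{n\leq N}|b_n|^2.$$
\end{proposition}

The classical large sieve would give $N+D^2\ell$. The gain comes from the next estimate, which is proved in \S\ref{sectoric}.

\begin{proposition}\label{toric}
Let $J\geq2$, let $p$ be prime, and let $\kappa,k_1,\dots,k_J\in\Ff_p^\times$. Then, with $y_{J+1}=y_1$,
$$\sum_{y_1,\dots,y_J\in\Ff_p^\times}\ \prod_{i=1}^Je_p(k_iy_i)S(\bar y_i,\kappa\bar y_{i+1};p)\ll_Jp^J.$$
\end{proposition}

For a matrix $A$ let $\|A\|_{2j}=(\tr(AA^*)^j)^{1/(2j)}$ be its Schatten norm. For $\nu\in\Zz$ and units $u,u'$ modulo $\ell$, define a matrix indexed by $(\Zz/\ell\Zz)^\times$:
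\begin{equation}\label{defK}
\mc K(a,a')=\frac1\ell\sumstar_{\substack{y,y'\bmod\ell\\y-y'\equiv\nu}}e_\ell(u\,\ov{ay}-u'\,\ov{a'y'}).
\end{equation}

\begin{lemma}\label{schatten}
Let $\mc K_Y$ be the submatrix of $\mc K$ on which $\|qa/\ell\|,\|qa'/\ell\|\leq1/(2Y)$. If $Y^j\geq\ell^2$, then $\|\mc K_Y\|_{2j}^{2j}\lesssim\ell^\flat\cdot(\ell,\nu)$.
\end{lemma}

\begin{proof}
Let $W_k$ be the diagonal matrix with entries $e_\ell(kqa)$, and let $\Phi=|Y^{-1}\sum_{0\leq k<Y}W_k|^2$. The entries of $\Phi$ are $\gg1$ on the index set of $\mc K_Y$. Therefore
\begin{equation}\label{words}
\|\mc K_Y\|_{2j}^{2j}\ll\tr(\Phi\mc K\Phi\mc K^*)^j=\mathbf E\,\tr(W_{k_1}\mc KW_{k_2}\mc K^*\cdots W_{k_{2j}}\mc K^*).
\end{equation}
Here the $k_i$ are independent random integers in $(-Y,Y)$, taking each value with probability at most $1/Y$.

By the Chinese remainder theorem the last trace is a product of traces of the same shape modulo the prime powers $p^v\,\|\,\ell$. Each local matrix \eqref{defK} is a contraction, being a product of submatrices of unitary matrices. So each local trace is at most $p^v$ in modulus. The primes dividing $\ell^\flat\nu$ thus contribute at most $\ell^\flat\cdot(\ell,\nu)$.

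Now let $p\,\|\,\ell$ and $p\nmid q\nu$. We keep the same notation for the local matrices. Put $\alpha=u\,\ov{a\nu}$ and $\alpha'=u'\,\ov{a'\nu}$. The substitution $x=y'/y$ gives
$$p\,\mc K(a,a')=e_p(\alpha+\alpha')S(\alpha,\alpha';p)-1.$$
Thus, up to a matrix of trace norm at most $1$, $\mc K$ equals $\Delta\mc S\Delta'$. Here $\Delta,\Delta'$ are diagonal and unitary, and $\mc S(a,a')=S(\bar a,\kappa\ov{a'};p)/p$ with $\kappa\neq0$. The matrix $\mc S$ is a real symmetric contraction. All entries of $\mc S^2-\mathrm{Id}$ equal $-p^{-1}-p^{-2}$, so this matrix also has trace norm at most $1$. The factors $\Delta,\Delta'$ cancel in the trace, which is therefore
$$\tr(W_{k_1}\mc SW_{k_2}\mc S\cdots W_{k_{2j}}\mc S)+O(1).$$
If the cyclic word has length at least $4$ and $p\mid k_i$, we replace $W_{k_{i-1}}\mc S^2W_{k_{i+1}}$ by $W_{k_{i-1}+k_{i+1}}$, at a cost $O(1)$. We repeat this as long as possible. If we reach a word with no index divisible by $p$, the trace is $O(1)$ by Proposition \ref{toric}. Otherwise we reach a word of length $2$ with an index divisible by $p$. In that case there are $j$ disjoint non-empty sets $I\subset\{1,\dots,2j\}$ with $p\mid\sum_{i\in I}k_i$, and we call $(k_i)$ \emph{degenerate} at $p$.

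For squarefree $s$, let $\pi(s)$ be the probability that $(k_i)$ is degenerate at every $p\mid s$. We have shown that \eqref{words} is $\lesssim\ell^\flat\cdot(\ell,\nu)\sum_{s\mid\ell}\mu^2(s)s\pi(s)$.

If $s\leq Y$, then $k_i$ falls in a given class modulo $s$ with probability at most $3/s$. There are $\lesssim s^j$ degenerate tuples modulo $s$, so $\pi(s)\lesssim s^{-j}$. For a prime $p>Y^{1/2}$ we have $\pi(p)\ll(1/p+1/Y)^j\ll Y^{-j/2}$. Any $s>Y$ has either such a prime factor or a divisor in $(Y^{1/2},Y]$, so that $\pi(s)\lesssim Y^{-j/2}\leq1/\ell$. In all cases $s\pi(s)\lesssim1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{LS}]
Let $N'=TN$, and let $A_d$ be the set of units $a$ modulo $d\ell$ with $\|qa/(d\ell)\|\leq T/H$. Let $\mc A$ be the matrix with entries $(d\ell)^{-1/2}S(\bar a,n;d\ell)$. Its rows are indexed by the pairs $(d,a)$ with $a\in A_d$, and its columns by $1\leq n\leq N'$. Inserting $w(n/N')$ and applying Poisson summation, we get $\mc A\mc A^*\leq\Gamma$ as Hermitian forms, where
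$$\Gamma(d,a;d',a')=\frac{N'}{\ell\sqrt{dd'}}\sum_{\nu\in\Zz}\what w\Bigl(\frac{N'\nu}{dd'\ell}\Bigr)\sumstar_{\substack{x\bmod d\ell,\ x'\bmod d'\ell\\xd'-x'd\equiv\nu\bmod dd'\ell}}e_{d\ell}(\ov{ax})\,e_{d'\ell}(-\ov{a'x'}).$$

\emph{The zero frequency.} Here $d=d'$ and $x=x'$. By Parseval this part of $\Gamma$ has operator norm $O(N')$.

\emph{The non-zero frequencies.} Call this part $\Gamma_1$, and consider its block $\Gamma_1^{d,d'}$. Reduction modulo $\ell$ maps $A_d$ into the index set of $\mc K_Y$, since $dT/H\leq1/(2Y)$. It is injective, since $2T/H<1/d$ and $(d,q)=1$.

Modulo $dd'$, the congruence has at most $(d,d')$ solutions $(x\bmod d,\,x'\bmod d')$, and none unless $(d,d')\mid\nu$. For each solution, the phases modulo $d$ and $d'$ only multiply rows and columns by numbers of modulus $1$. With $y=xd'$ and $y'=x'd$, the sum modulo $\ell$ is $\ell\mc K(a,a')$, where $u=d'\bar d$ and $u'=d\ov{d'}$. Lemma \ref{schatten} gives
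$$\|\Gamma_1^{d,d'}\|_{2j}\lesssim\frac{N'}D\sum_{\substack{0<|\nu|\leq64D^2\ell/N'\\(d,d')\mid\nu}}(d,d')\,(\ell,\nu)\,(\ell^\flat)^{1/(2j)}\lesssim D\ell\,(\ell^\flat)^{1/(2j)}.$$
For a row of blocks we have $\|(A_1,\dots,A_n)\|_{2j}^2=\|\sum A_iA_i^*\|_j\leq\sum\|A_i\|_{2j}^2$, and the same holds for a column. Hence
\begin{equation}\label{Gamma1}
\|\Gamma_1\|_{2j}\leq\Bigl(\sum_{d,d'}\|\Gamma_1^{d,d'}\|_{2j}^2\Bigr)^{1/2}\lesssim D^2\ell\,(\ell^\flat)^{1/(2j)}.
\end{equation}

\emph{Dilations.} Assume $\sum|b_n|^2=1$. For $1\leq t\leq T$ let $b^{(t)}$ be the vector with entry $b_n$ at $tn$, and $0$ elsewhere. If $(t,d\ell)=1$ then $S(\bar a,n;d\ell)=S(\ov{ta},tn;d\ell)$. Moreover $ta\in A_d$ whenever $\|qa/(d\ell)\|\leq1/H$. Each $d\ell$ is coprime to $\gtrsim T$ values of $t$. So the sum to be estimated is $\lesssim T^{-1}\sum_t\|\mc Ab^{(t)}\|^2$.

Let $v_i$ be an orthonormal eigenbasis of $\mc A^*\mc A$, with decreasing eigenvalues $\mu_i$. By Weyl's inequality, $\mu_i\leq O(N')+\sigma_i$, where $\sigma_i$ are the decreasing singular values of $\Gamma_1$ (completed by zeros). Put $\rho_i=\sum_t|\langle b^{(t)},v_i\rangle|^2$. Then $\sum_i\rho_i\leq T$, and
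$$\rho_i\leq\sum_t\sum_{n:\ t\mid n}|v_i(n)|^2\lesssim1$$
by the divisor bound. H\"older's inequality now gives
$$\sum_t\|\mc Ab^{(t)}\|^2=\sum_i\mu_i\rho_i\lesssim TN'+T^{1-1/(2j)}\|\Gamma_1\|_{2j},$$
and we conclude by \eqref{Gamma1}.
\end{proof}

\subsection{Proof of Proposition \ref{mass}: the final steps}
We return to the parameters in \eqref{params}. If $\theta\in\mc B$ and $|\theta-a/(d\ell)|\leq2/X$, then $\|qa/(d\ell)\|\leq3R^{-4}$. By Proposition \ref{cover},
$$\int_{\mc B}|F|^2\lesssim\frac XP+\frac1{RB^2}\sum_{\ell\leq L}\mc M(\ell),\qquad\mc M(\ell)=\sum_{d\in\mc P}\ \sumstar_{\substack{a\bmod d\ell\\\|qa/(d\ell)\|\leq3R^{-4}}}I_2\Bigl(\frac a{d\ell}\Bigr).$$
In view of \eqref{params}, we must show that $\sum_\ell\mc M(\ell)\lesssim(DL)^2P^{-2}$.

Lemma \ref{trivial} gives $\mc M(\ell)\lesssim D^2L$ for every $\ell$. The integer $\ell^\flat$ is a squarefull number times a divisor of $q$. Hence $\lesssim LP^{-2}$ integers $\ell\leq L$ have $\ell^\flat>P^4$, and these contribute acceptably. It remains to prove that $\mc M(\ell)\lesssim D^2LP^{-2}$ when $\ell^\flat\leq P^4$.

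Only $O(1)$ primes $p\in\mc P_1\cup\mc P_2$ divide $\ell$. For the $d$ divisible by such a $p$, we apply Lemma \ref{trivial} with $(p\ell,4R)$ in place of $(\ell,D)$. This gives $\lesssim R^3L+D^2LP/G$, which is small enough.

For the other $d$ we insert \eqref{IZ}, with $N\lesssim D^2LP/G$. The terms $n_1>P^7$ are acceptable by Lemma \ref{trivial}. If $n_1\leq P^7<R$, then $n_1\mid\ell$; put $\ell'=\ell/n_1$. Reduction of $a$ modulo $d\ell'$ is at most $n_1$-to-one, and $\|qa/(d\ell')\|\leq3P^7R^{-4}$. For each $t$ and each sign we may therefore apply Proposition \ref{LS} to $\ell'$, with
$$j=2k,\qquad Y=\lceil R\rceil,\qquad T=P^{8k+4},\qquad H=R^4/(3P^7).$$
Its hypotheses hold because $L\leq R^k$ and $8k+11<24k^2$. Since $\ell'^\flat\leq P^4$, we obtain
$$\Bigl(T\frac{D^2LP}{Gn_1^2}+\frac{D^2L}{n_1}\Bigl(\frac{P^4}T\Bigr)^{1/(4k)}\Bigr)n_1^{5/7}\ll D^2LP^{-2},$$
where we used \eqref{RS}. This proves Proposition \ref{mass}, and with it Theorem \ref{thmA}.

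\section{Proof of Theorem \ref{thmB}}

\subsection{First transformations}
Write $p=q_0$. We may assume that $\|\what K_1\|_\infty=1$. We may also assume that $Z\leq X$ and $p^3\leq X$, for otherwise the trivial bound suffices. Let $\mc F$ be the sheaf underlying $K_0$. Since it is Fourier, $K_0$ and $\what K_0$ are bounded, and its Fourier transform $\what{\mc F}$ has $O(1)$ singular points \cite[\S8]{FKM}. Put
$$C=(X/p)^{1/2},\quad M=q_1/C,\quad R=C/p,\quad L_0=R^{1/2}M^{-1/4},\quad N=X^\eps Z^3Cp^2.$$
Our hypotheses imply
\begin{equation}\label{sizes}
M^2\leq p,\qquad1\leq R<p,\qquad R\lesssim M^3,\qquad M^2L_0\leq p,\qquad q_1\leq p^2.
\end{equation}
The claimed bound is $\lesssim Z^{3/2}(XN)^{1/2}+Z^3XM^{5/8}C^{-1/4}$.

By Fourier inversion,
$$\mc C_V(X;\varphi,K)=\frac1{q^{1/2}}\sum_{b\bmod q_1}\ \sum_{u\bmod p}\what K_1(-b)\what K_0(-u)\sum_n\lambda(n)e\Bigl(\frac{nb}{q_1}+\frac{nu}p\Bigr)V\Bigl(\frac nX\Bigr).$$
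For each $b$ choose a reduced fraction $a/c$ with $c\leq C$ and $|pb/q_1-a/c|\leq1/(cC)$. Let $m=pbc-aq_1$. Then
$$|m|\leq M,\qquad m\equiv-aq_1\bmod cp,\qquad\frac b{q_1}+\frac up=\frac{a+uc}{cp}+\frac m{cq}.$$
The triple $(c,m,a\bmod c)$ determines $b$. The integer $g=(c,q_1)$ divides $m$, and a given pair $(c,m)$ allows at most $g$ classes $a\bmod c$. So each $c$ arises from at most $2M$ values of $b$ with $m\neq0$.

We discard those $b$ with $m\neq0$ for which $c\leq M$, or $p\mid c$, or $a\bar c\in\Ff_p$ is a singular point of $\what{\mc F}$. For given $m$, the last two conditions confine $c$ to $O(1)$ classes modulo $p$. So we discard $\lesssim M^2+MR$ values of $b$. For each remaining $b$ we have $p\nmid c$, and we discard the one $u$ with $p\mid a+uc$. By \eqref{miller}, \eqref{sizes} and $q_1/p=MR$, the total cost is
$$\lesssim ZX^{3/4}\bigl(M^{3/2}R^{-1/2}+(MR)^{1/2}\bigr)\ll ZX^{3/4}p^{3/4}.$$

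Now apply Lemma \ref{voronoi} with modulus $cp$ and $W(x)=V(x)e(mXx/(cq))$. We have $W^{(j)}\ll(ZC/c)^j$, and $\widetilde W(\frac12-it)\ll Z(1+|t|)^{-1/2}$ by the second derivative test. So the integral over $t$ costs $\lesssim Z^{3/2}(C/c)^{1/2}$.

If $p\mid n_1$, the Kloosterman sum does not depend on $u$, and the sum of $\what K_0(-u)$ is $O(p^{1/2})$. By Weil's bound and \eqref{RS}, these terms contribute $\lesssim Z^{3/2}(XN)^{1/2}q_1^{1/2}p^{-8/7}$. This is acceptable by \eqref{sizes}.

In the other terms $c=n_1d$. Fix the sign, $n_1$ and $g$. Fix a dyadic range $C/P<c\leq2C/P$ with $P\geq2$. Fix also either $m=0$ or a dyadic range $M_1\leq|m|<2M_1$. Put $D=C/(Pn_1)$ and $N_1=N/n_1^2$. By Cauchy--Schwarz and \eqref{RS}, the contribution $\Sigma$ of this family of $b$ satisfies
\begin{equation}\label{Sigma}
|\Sigma|^2\lesssim\frac{Z^3XP}{q_1n_1^{2/7}}\,\mc Q,\qquad\mc Q=\sum_{n\in\Zz}w\Bigl(\frac n{N_1}\Bigr)\Bigl|\sum_b\alpha_b\psi_b(n)\Bigr|^2,
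\end{equation}
for some $|\alpha_b|\leq1$. Here
\begin{gather*}
\psi_b(n)=\frac1{pd^{1/2}}\sum_u\what K_0(-u)S(\ov{a+uc},n;dp)=\frac1{(dp)^{1/2}}\sumstar_{x\bmod dp}e_d(\ov{pax})z_b(x)e_{dp}(nx),\\
z_b(x)=\frac1{p^{1/2}}\sum_{y\in\Ff_p^\times}\what K_0(a\bar c+y)e_p(-\ov{cdxy}).
\end{gather*}
Poisson summation gives
\begin{equation}\label{poisson}
\mc Q=\frac{N_1}{p^{1/2}}\sum_{\nu\in\Zz}\sum_{b,b'}\frac{\alpha_b\ov{\alpha_{b'}}}{\sqrt{dd'}}\what w\Bigl(\frac{N_1\nu}{dd'p}\Bigr)\mc Z\sumstar_{\substack{x\bmod d,\ x'\bmod d'\\xd'-x'd\equiv\nu\bmod dd'}}e_d(\ov{pax})e_{d'}(-\ov{pa'x'}),
\end{equation}
where
$$\mc Z=\frac1{p^{1/2}}\sum_{\substack{x,x'\in\Ff_p^\times\\xd'-x'd=\nu}}z_b(x)\ov{z_{b'}(x')}.$$
Only $|\nu|\leq\mc V:=4D^2p/N_1\leq R/P^2<p$ occur. For given $\nu$, the factor $\mc Z$ depends only on $m,m',d,d'$ modulo $p$. The following result, proved in \S\ref{secshift}, shows that $\mc Z\ll1$ when $\nu\neq0$.

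\begin{proposition}\label{shift}
Let $\alpha,\alpha'\in\Ff_p$ be points where $\what{\mc F}$ is lisse, and let $\beta,\beta',\nu\in\Ff_p^\times$. Put $z(v)=p^{-1/2}\sum_{y\neq0}\what K_0(\alpha+y)e_p(\beta\,\ov{vy})$, and define $z'$ in the same way from $\alpha',\beta'$. Then
$$\sum_{v\neq0,\nu}z(v)\ov{z'(v-\nu)}\ll p^{1/2}.$$
\end{proposition}

\subsection{Contribution of the zero frequency}
If $\nu=0$ then $d=d'$ and $x=x'$. For given $d$, each class $a+uc$ modulo $dp$ arises from $O(n_1)$ pairs $(b,u)$, because $c>M$ or $m=0$. By Parseval, the zero frequency contributes to $\mc Q$ at most $O(N_1n_1)$ times the number of $b$.

For a family with $m\neq0$ this number is $O(MD)$. The contribution to $|\Sigma|^2$ is then
\begin{equation}\label{diag}
\lesssim Z^3XNn_1^{-16/7}.
\end{equation}

A family with $m=0$ has the single modulus $c=g$, and at most $c$ members. Here the classical large sieve gives $\mc Q\ll(N_1+dp)n_1c\ll Nc$. Since $C\lesssim q_1$, we get $|\Sigma|^2\lesssim Z^3XN$. There are $\lesssim1$ such families, so from now on $m,m'\neq0$.

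\subsection{Contribution of the non-zero frequencies}

\subsubsection{Reciprocity}
Fix $\nu\neq0$. Write $d=hf$ with $h\mid(q_1n_1\nu)^\infty$ and $(f,q_1n_1\nu)=1$, and likewise $d'=h'f'$. There are $\lesssim1$ pairs $(h,h')$, and we fix one. Then $b$ is determined by $f$ and the \emph{label} $\mu=(m,\,a\bmod n_1h)$. Each $m$ is a multiple of $g$ and carries at most $g$ labels. Also $g\mid n_1h$ and $(f,m)=1$.

The congruence in \eqref{poisson} requires $(f,f')=1$. It then says that $x\equiv\nu\ov{d'}\bmod f$, that $x'\equiv-\nu\bar d\bmod f'$, and that $y=xf'\bmod h$ and $y'=x'f\bmod h'$ satisfy
$$yh'-y'h\equiv\nu\bmod hh'.$$
There are at most $(h,h')$ such pairs $(y,y')$, and none unless $(h,h')\mid\nu$. In particular $g_1=g/(g,n_1)$ divides $\nu$. We fix $(y,y')$. Then
$$e_d(\ov{pax})=e_f(-q_1d'\,\ov{phm\nu})\,e_h(f'\,\ov{pfay}).$$
Reciprocity in the first factor turns this into
$$e\Bigl(\frac{k_\mu f'\,\ov{pf}}{m\nu}\Bigr)\,e_p(q_1d'\,\ov{dm\nu})\,e\Bigl(-\frac{q_1d'}{pm\nu d}\Bigr),\qquad k_\mu=\frac{q_1h'+m\nu\,\ov{ay}}h.$$
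The number $k_\mu$ is an integer, because $m\equiv-aq_1$ and $\nu\equiv yh'$ modulo $h$. Moreover $(k_\mu,m)\mid q_1h'$. The factor $e_{d'}(-\ov{pa'x'})$ has the same form, with primed and unprimed letters exchanged and with an integer $k'$ such that $(k',m')\mid q_1h$.

The two archimedean phases form a function of $v=\log(d'/d)\ll1$, namely $e(A_1e^v+A_2e^{-v})$, where
$$|A_1|\asymp|A_2|\asymp\Theta:=\frac{MR}{M_1|\nu|}\geq1.$$
Either the second or the third derivative of the phase is $\gg\Theta$. After a smooth cutoff, the Fourier transform in $v$ is therefore $O(\Theta^{-1/3})$, and it is negligible beyond $X^\eps\Theta$. This is uniform in $m,m'$. So we can separate $d$ from $d'$ at a cost $\lesssim\Theta^{2/3}$. The weight $\what w$ is separated at a cost $O(1)$. Finally we detect $(f,f')=1$ by M\"obius inversion, replacing $(f,f')$ by $(lf,lf')$.

With $F=2D/(lh)$ and $F'=2D/(lh')$, we are left, for each label $\mu'$, with
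$$\mc T=\sum_{\substack{f'\leq F'\\(f',m'\nu)=1}}\Bigl|\sum_\mu\sum_{\substack{f\leq F\\(f,m\nu)=1}}\mc Z_{\mu,f}(f')\,e\Bigl(\frac{k_\mu f'\,\ov{pf}}{m\nu}+\frac{k'f\,\ov{pf'}}{m'\nu}\Bigr)\Bigr|.$$
Here the functions $\mc Z_{\mu,f}$ are bounded and $p$-periodic.

\begin{lemma}\label{bilinear}
If $F\gg M^2|\nu|$, then
$$\mc T^2\lesssim(FF')^2(k',m')^{1/2}M_1^{-1/2}\Bigl(\frac{pM_1^3}{F'}+g^2\Bigr).$$
\end{lemma}

\begin{proof}
Split $f$ into classes $f_0$ modulo $\nu$. In each class we remove the factor $e(k'f_0\ov{pf'}/(m'\nu))$, after which the condition $(f',\nu)=1$ can be dropped. Cauchy--Schwarz over $(f_0,f')$ gives
$$\mc T^2\leq F'|\nu|\sum_{\mu_1,\mu_2}\ \sum_{f_1\equiv f_2\bmod\nu}\Bigl|\sum_{(f',m')=1}w\Bigl(\frac{f'}{F'}\Bigr)\mc Z_{\mu_1,f_1}(f')\ov{\mc Z_{\mu_2,f_2}(f')}\,e\Bigl(f'\xi+\frac{k'j\,\ov{pf'}}{m'}\Bigr)\Bigr|.$$
Here $j=(f_1-f_2)/\nu$, and $\xi=\xi_1-\xi_2$ with $\xi_i=k_{\mu_i}\ov{pf_i}/(m_i\nu)$. Apply Poisson summation modulo $pm'$. We bound the complete sum modulo $p$ trivially, and the Kloosterman sum modulo $m'$ by Weil's bound. The inner sum is then
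$$\lesssim F'M_1^{-1/2}(k',m')^{1/2}\sum_{s\mid(j,m')}s^{1/2}\,\mc N(pm'\xi),$$
where $\mc N(x)$ is the number of integers within $2pM_1/F'$ of $x$.

Fix $s\mid m'$, and fix the common class of $f_1,f_2$ modulo $s\nu$. Then $\ov{f_i}$ modulo $m_i\nu$ lies in a fixed class modulo $(s,m_i)\nu$. This leaves $|m_i|/(s,m_i)$ values. Each is taken $\ll F/([s,m_i]|\nu|)$ times, by our assumption on $F$. Over these values, $pm'\xi_i$ is uniformly distributed on a coset of a finite subgroup of $\Rr/\Zz$. The order of this subgroup is a multiple of $m_i^*=|m_i|/(m_i,q_1h'm'^2)$. Summing over the $s|\nu|$ classes, we find
$$\sum_{f_1\equiv f_2\bmod s\nu}\mc N(pm'\xi)\ll\frac{F^2}{s|\nu|}\Bigl(\frac{pM_1}{F'}+\frac1{[m_1^*,m_2^*]}\Bigr).$$
There are $O(M_1)$ labels, and each value of $m^*$ comes from $\lesssim g$ of them. Since $\sum_{x,y\leq M}1/[x,y]\lesssim1$, the lemma follows.
\end{proof}

\subsubsection{Summing up}
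Let $L=n_1l\max(h,h')$, so that $L\geq g$. Then $(h,h')FF'\leq4D^2n_1/(lL)$ and $F,F'\geq C/(PL)$. We claim that
\begin{equation}\label{claim}
(h,h')\,\Theta^{2/3}\sum_{\mu'}\mc T\lesssim\frac{D^2n_1}l\Bigl(\frac R{|\nu|}\Bigr)^{2/3}\frac{M^{9/4}}{R^{1/2}}\,P^{1/2}g^{1/4}.
\end{equation}
If $L>L_0$, this follows from the trivial bound $\sum_{\mu'}\mc T\ll M_1^2FF'$.

If $L\leq L_0$, then $F\geq M^2R/P\geq M^2|\nu|$ by \eqref{sizes}, so Lemma \ref{bilinear} applies. Since $\sum_{\mu'}(k',m')^{1/4}\lesssim M_1g^{1/4}$, it gives
$$\sum_{\mu'}\mc T\lesssim FF'g^{1/4}\bigl(M_1^{9/4}(PL/R)^{1/2}+gM_1^{3/4}\bigr).$$
After multiplication by $\Theta^{2/3}$ this is still increasing in $M_1\leq M$. Now \eqref{claim} follows from $g\leq L$ and $R\lesssim M^3$.

We sum \eqref{claim} over $l,h,h'$, and over the multiples $\nu$ of $g_1$ with $0<|\nu|\leq\mc V$. Note that $g^{1/4}/g_1\leq n_1^{1/4}$ and $N_1\mc V^{1/3}R^{2/3}\lesssim Z^2Xn_1^{-2}P^{-2/3}$. So the non-zero frequencies contribute to $\mc Q$ at most
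$$\lesssim\frac{N_1\mc V^{1/3}R^{2/3}}{p^{1/2}D}\cdot\frac{D^2M^{9/4}}{R^{1/2}}P^{1/2}n_1^{5/4}\lesssim\frac{Z^2Xq_1M^{5/4}}{C^{1/2}Pn_1^{7/4}}.$$
Together with \eqref{Sigma} and \eqref{diag}, this yields
$$\Sigma\lesssim Z^{3/2}(XN)^{1/2}n_1^{-8/7}+Z^{5/2}XM^{5/8}C^{-1/4}n_1^{-57/56}.$$
The sum over $n_1$ converges, and there are $\lesssim1$ choices of $g,P,M_1$. This proves Theorem \ref{thmB}.

\section{Square-root cancellation in the complete sums}

We write $\mc L(f)$ for the Artin--Schreier sheaf with trace function $e_p(f)$. Cohomology is taken over $\ov\Ff_p$.

\subsection{Proof of Proposition \ref{toric}}\label{sectoric}
Open the Kloosterman sums. We must bound the sum of $e_p(f)$ over the torus $\Tt=\Gm^{2J}$ with coordinates $x_i,y_i$, where
$$f=\sum_{i\bmod J}(A_i+B_i+C_i),\qquad A_i=k_iy_i,\quad B_i=\frac{x_i}{y_i},\quad C_i=\frac\kappa{x_iy_{i+1}}.$$
The Betti numbers of $\mc L=\mc L(f)$ are bounded in terms of $J$ \cite{Ka2}. By the trace formula and Deligne's theorem \cite{Del}, it suffices to prove
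\begin{equation}\label{vanish}
H^n_c(\Tt,\mc L)=0\quad\text{for }n>2J.
\end{equation}
For even $J$, the polynomial $f$ is degenerate with respect to its Newton polytope, so the theorems of \cite{AS,DL} do not apply. We use a toric compactification as in \cite{DL}, and show that all the troublesome boundary strata lie over one affine toric variety. See \cite{Ful} for the facts on toric varieties.

\subsubsection{The troublesome directions}
For a real cocharacter $\phi$ of $\Tt$, the \emph{degree} of a monomial is its order of pole in the direction $\phi$. Let $a_i,b_i,c_i$ be the degrees of $A_i,B_i,C_i$. The $a_i,b_i$ are linear coordinates for $\phi$, and
$$a_i+a_{i+1}+b_i+c_i=0.$$
Call $\phi$ \emph{dominated} if there is a coordinate $z$ of $\Tt$ with the following property: among the monomials of $f$ involving $z$, one has a positive degree which is strictly larger than the others. The coordinate $x_i$ occurs in $B_i,C_i$, and $y_i$ occurs in $A_i,B_i,C_{i-1}$. All exponents are $\pm1$.

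Suppose that $\phi$ is not dominated. Then for each $i$ we have $b_i=c_i$, or else $b_i,c_i\leq0$. Hence $|b_i|\leq|a_i|+|a_{i+1}|$. If $a_i>0$, then $b_i\geq a_i$ or $c_{i-1}\geq a_i$. In the first case $a_{i+1}=-a_i-2b_i\leq-3a_i$, and in the second case $a_{i-1}\leq-3a_i$. Each index has at most two neighbours, so
$$3\sum_i\max(a_i,0)\leq2\sum_i\max(-a_i,0).$$
With $\tau=-\sum a_i$, this says that $\sum|a_i|\leq5\tau$. So $\phi$ lies in the rational cone
$$\sigma=\{|a_i|\leq5\tau,\ |b_i|\leq5\tau\text{ for all }i\},$$
which contains no line.

\subsubsection{Reduction to a local statement}
Consider the complete fan cut out by the following hyperplanes: those which define $\sigma$, those on which a monomial of $f$ has degree $0$, and those on which two monomials have equal degrees. Let $\ov\Tt$ be the associated proper toric variety. Let $\mc U\subset\ov\Tt$ be the open subset given by the cones contained in $\sigma$. Write $j:\Tt\to\mc U$ and $j':\mc U\to\ov\Tt$ for the inclusions.

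The natural map from $\mc U$ to the affine toric variety $\mc U_\sigma$ is proper. So $H^n(\mc U,j_!\mc L)$ is the cohomology of the extension of $\mc L$ by zero to $\mc U_\sigma$. By Artin's theorem it vanishes for $n>2J$.

We show below that the stalks of $\mc R=Rj'_*j_!\mc L$ vanish outside $\mc U$. Then $\mc R=j'_!j_!\mc L$. This gives $H_c^n(\Tt,\mc L)=H^n(\mc U,j_!\mc L)$, and \eqref{vanish} follows.

\subsubsection{Vanishing of the stalks}
Let $t_0\notin\mc U$ be a geometric point. It lies in the orbit $O_\rho$ of a cone $\rho\not\subset\sigma$. Choose $\phi\notin\sigma$ in the relative interior of $\rho$. It is dominated, say for the coordinate $z$ and the monomial $A$. Let $A'$ run over the monomials of $f$ involving $z$, and let $\epsilon(A')=\pm1$ be the exponent of $z$ in $A'$. By the choice of the fan, $1/A$ and the $A'/A$ with $A'\neq A$ are regular on the affine chart $\mc U_\rho$, and they vanish on $O_\rho$.

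Let $\Gm$ act on $\mc U_\rho$ by scaling $z$. Define $\mc Y\subset\mc U_\rho\times\Gm\times\Aa^1$ by the equation
$$\Psi(t,u,s):=\sum_{A'}\frac{A'}A(t)\,\bigl(u^{\epsilon(A')}-1\bigr)-\frac s{A(t)}=0.$$
For $t\in\Tt$ this equation reads $f(ut)=f(t)+s$. The line $\Lambda=\{t_0\}\times\{1\}\times\Aa^1$ lies in $\mc Y$, and $\partial\Psi/\partial u=\pm1$ along it. Hence $\pi_1:(t,u,s)\mapsto t$ is a smooth map $\mc Y\to\mc U_\rho$ near $\Lambda$. The involution $(t,u,s)\mapsto(ut,u^{-1},-s)$ multiplies $\Psi$ by a unit and preserves $\Lambda$. So $\pi_2:(t,u,s)\mapsto ut$ is also smooth near $\Lambda$.

The open sets $\Tt$ and $\mc U$ are stable under the action, so each has the same preimage under $\pi_1$ and $\pi_2$. Over $\Tt$ we have $\pi_2^*\mc L\simeq\pi_1^*\mc L\otimes\mc L(s)$, and $\mc L(s)$ is lisse on all of $\mc Y$. Smooth base change and the projection formula give
$$\pi_2^*\mc R\simeq\pi_1^*\mc R\otimes\mc L(s)$$
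near $\Lambda$. Both maps are constant on $\Lambda\simeq\Aa^1$, with value $t_0$. So for each $n$, the constant sheaf on $\Aa^1$ with fibre $\mc H^n(\mc R)_{t_0}$ is isomorphic to its twist by $\mc L(s)$. Since $\mc L(s)$ is not geometrically constant, this fibre is zero. \qed

\subsection{Proof of Proposition \ref{shift}}\label{secshift}
For good sheaves and $\alpha,\alpha'\neq0$ this is proved in \cite[\S4]{LM}. We also compare singularities, by a shorter route. We use two facts from \cite[\S\S7.3--7.5]{Ka1}. First, the Fourier transform of a Fourier sheaf is a Fourier sheaf. Second, if the sheaf is tame at $\infty$, then its transform is lisse on $\Gm$ and tame at $0$. The complexity stays bounded under all our operations \cite[\S8]{FKM}.

Let $\mc G$ be the middle extension of the pull-back of $\what{\mc F}$ by $t\mapsto\alpha+1/t$. It is geometrically irreducible and non-constant, and it is unramified at $\infty$. So it is a Fourier sheaf. Up to sign and an error $O(p^{-1/2})$, the function $z$ is the trace function of the pull-back $\mc H$ of $\what{\mc G}$ by $v\mapsto\beta/v$. The sheaf $\mc H$ is geometrically irreducible and non-constant, lisse on $\Gm$, and tame at $\infty$. The affine line has no non-trivial tame covering, so $\mc H$ is ramified at $0$.

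The sheaf attached to $v\mapsto z'(v-\nu)$ is geometrically irreducible as well, but it is lisse at $0$. The two sheaves are therefore not geometrically isomorphic, and the bound follows from Deligne's theorem \cite{Del}. \qed

\begin{thebibliography}{KLMS}
\bibitem[AS]{AS} A. Adolphson and S. Sperber, \emph{Exponential sums and Newton polyhedra: cohomology and estimates}, Ann. of Math. 130 (1989).
\bibitem[ALM]{ALM} K. Aggarwal, W. H. Leung and R. Munshi, \emph{Short second moment bound and subconvexity for $\mathrm{GL}(3)$ $L$-functions}, arXiv:2206.06517.
\bibitem[Blo]{Blo} V. Blomer, \emph{Subconvexity for twisted $L$-functions on $\mathrm{GL}(3)$}, Amer. J. Math. 134 (2012).
\bibitem[DLY]{DLY} A. Dasgupta, W. H. Leung and M. P. Young, \emph{The second moment of the $\mathrm{GL}_3$ standard $L$-function on the critical line}, arXiv:2407.06962.
\bibitem[Del]{Del} P. Deligne, \emph{La conjecture de Weil, II}, Publ. Math. IH\'ES 52 (1980).
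\bibitem[DL]{DL} J. Denef and F. Loeser, \emph{Weights of exponential sums, intersection cohomology, and Newton polyhedra}, Invent. Math. 106 (1991).
\bibitem[FKM]{FKM} \'E. Fouvry, E. Kowalski and Ph. Michel, \emph{Algebraic twists of modular forms and Hecke orbits}, Geom. Funct. Anal. 25 (2015).
\bibitem[Ful]{Ful} W. Fulton, \emph{Introduction to toric varieties}, Ann. of Math. Studies 131, 1993.
\bibitem[HN]{HN} R. Holowinsky and P. D. Nelson, \emph{Subconvex bounds on $\mathrm{GL}_3$ via degeneration to frequency zero}, Math. Ann. 372 (2018).
\bibitem[Ka1]{Ka1} N. M. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124, 1990.
\bibitem[Ka2]{Ka2} N. M. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. 7 (2001).
\bibitem[KS]{KS} H. Kim and P. Sarnak, \emph{Refined estimates towards the Ramanujan and Selberg conjectures}, appendix to a paper of H. Kim, J. Amer. Math. Soc. 16 (2003).
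\bibitem[KLMS]{KLMS} E. Kowalski, Y. Lin, Ph. Michel and W. Sawin, \emph{Periodic twists of $\mathrm{GL}_3$-automorphic forms}, Forum Math. Sigma 8 (2020).
\bibitem[LM]{LM} Y. Lin and Ph. Michel, \emph{On algebraic twists with composite moduli, II}, arXiv:2605.06363.
\bibitem[Mil]{Mil} S. D. Miller, \emph{Cancellation in additively twisted sums on $\mathrm{GL}(n)$}, Amer. J. Math. 128 (2006).
\bibitem[MS]{MS} S. D. Miller and W. Schmid, \emph{Automorphic distributions, $L$-functions, and Voronoi summation for $\mathrm{GL}(3)$}, Ann. of Math. 164 (2006).
\bibitem[Mu1]{Mu1} R. Munshi, \emph{Shifted convolution sums for $\mathrm{GL}(3)\times\mathrm{GL}(2)$}, Duke Math. J. 162 (2013).
\bibitem[Mu2]{Mu2} R. Munshi, \emph{The circle method and bounds for $L$-functions, II}, Amer. J. Math. 137 (2015).
\bibitem[Mu3]{Mu4} R. Munshi, \emph{The circle method and bounds for $L$-functions, IV}, Ann. of Math. 182 (2015).
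\bibitem[PP]{PP} R. Pal and S. Pal, \emph{On shifted convolution sums of $\mathrm{GL}(3)$-Fourier coefficients with an average over shifts}, arXiv:2510.15799.
\bibitem[Pas]{Pas} A. Pascadi, \emph{Non-abelian amplification and bilinear forms with Kloosterman sums}, arXiv:2511.08445.
\bibitem[SX]{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991).
\bibitem[Shk]{Shk} I. D. Shkredov, \emph{Modular hyperbolas and bilinear forms of Kloosterman sums}, J. Number Theory 220 (2021).
\bibitem[You]{You} M. P. Young, \emph{The large sieve for self-dual Eisenstein series of varying levels}, Acta Arith. 214 (2024), 39--88; arXiv:2208.03358.
\end{thebibliography}

\end{document}
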